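\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumptions}[lemma]{Assumptions}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sT}{\mathsf{T}}
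\newcommand{\one}{\mathbf{1}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\ov}{\overline}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\begin{center}
{\Large\bf Unclassifiably many hyperfinite subfactors of small index\vspace{0.5ex}\\ with the same standard invariant}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Brothier and Vaes found a standard invariant of index $6$ that is shared by unclassifiably many irreducible hyperfinite subfactors, and whose hyperfinite realizations can be given any fundamental group from a large family of subgroups of $\R_+$. We prove both statements for the Temperley-Lieb-Jones invariant at index $5$ and at every index $1+4\cos^2(\pi/n)$, $n\geq 7$. The smallest of these indices is $4.2469\ldots$, which lies below the Haagerup index. We also prove them for the Fuss-Catalan invariant $A_3*A_4$ of index $3+\sqrt5$, confirming a conjecture of Afzaly, Morrison and Penneys.
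\end{abstract}

\section{Introduction and statement of the main results}

A finite index inclusion $N\subset M$ of hyperfinite II$_1$ factors is determined by its standard invariant whenever that invariant is strongly amenable \cite{Po94}. This theorem of Popa covers all subfactors of finite depth and all subfactors of index at most $4$. Nonamenable invariants appear immediately above $4$, the simplest being the Temperley-Lieb-Jones (TLJ) invariant, with principal graph $A_\infty$. We study how soon after $4$ the standard invariant ceases to classify.

Bisch, Nicoara and Popa \cite{BNP07} found continuous families of irreducible hyperfinite subfactors of index $6$ with a common standard invariant. Brothier and Vaes \cite[Theorem A]{BV15} then constructed a family of this kind in which isomorphism is as complicated as conjugacy of ergodic transformations. The latter relation is not classifiable by countable structures \cite{Hj01} and is not Borel \cite{FRW11}. They also showed that the \emph{relative fundamental group}, which consists of the $\lambda>0$ for which the amplification $(N\subset M)^\lambda$ is isomorphic to $N\subset M$, can be any member of the class $\cS$ of \cite[Section 2]{PV10}. Every countable subgroup of $\R_+$ belongs to $\cS$, and so do uncountable subgroups of every Hausdorff dimension in $(0,1)$. Both \cite{BNP07} and \cite{BV15} use Bernoulli actions of a nonamenable group generated by two finite subgroups, and this forces the index to be at least $6$.

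At smaller indices the candidates are known. An irreducible subfactor of infinite depth and index in $(4,5\frac14]$ has either the TLJ invariant or, up to duality, the Fuss-Catalan invariant $A_3*A_4$ of \cite{BJ97}, whose index is $3+\sqrt5$; see \cite{JMS14,IMPPS15,AMP23}. Afzaly, Morrison and Penneys conjectured that the hyperfinite $A_3*A_4$ subfactors are unclassifiable as well \cite[Question 8]{AMP23}. Hyperfinite TLJ subfactors were constructed by Ocneanu at index $\|E_{10}\|^2=4.026\ldots$, and at many further indices in \cite{Sc90,Bi94,BC25,Ki26}. Their uniqueness is raised as an open problem in the introduction of \cite{BV15}. As far as we know, no two irreducible hyperfinite subfactors of index less than $6$ with the same standard invariant have been distinguished before.

\begin{theoremletter}\label{thm.A}
Let $d=1+4\cos^2(\pi/n)$ for an integer $n\geq 7$, or let $d=5$. Consider the irreducible hyperfinite subfactors of index $d$ with TLJ standard invariant.
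\begin{enumerate}
\item Every group in $\cS$ is the relative fundamental group of such a subfactor.
\item There is a family $S(\Delta)$ of such subfactors, indexed by the ergodic measure preserving automorphisms $\Delta$ of a standard nonatomic probability space, such that $S(\Delta_1)\cong S(\Delta_2)$ if and only if $\Delta_1$ and $\Delta_2$ are conjugate.
\end{enumerate}
\end{theoremletter}

\begin{theoremletter}\label{thm.B}
Statements 1 and 2 of Theorem \ref{thm.A} also hold for the irreducible hyperfinite subfactors of index $3+\sqrt5$ with standard invariant $A_3*A_4$, and for those with the dual invariant.
\end{theoremletter}

The range $n\geq7$ is exactly the range where $1+4\cos^2(\pi/n)>4$. For $n=7$ the index is $4.2469\ldots$, smaller than the Haagerup index $(5+\sqrt{13})/2=4.3027\ldots$. By the results quoted above, $5$ is the least integer index at which such a theorem can hold, and $3+\sqrt5$ is the least index at which it can hold for an irreducible invariant other than TLJ.

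A full converse to Popa's theorem would give the same conclusions for every nonamenable standard invariant of an irreducible hyperfinite subfactor. We do not prove this. In particular, the indices between $4$ and $4.2469\ldots$ remain open. Our constructions use graphs having two leaves at one vertex, and do not apply to $E_{10}$.

Since no Bernoulli action is available, we build our subfactors from a sequence of biunitary connections of rapidly growing size. The main new ingredient is a family of connections $W_\pi$ on a fixed graph, parametrized by the finite dimensional unitary representations $\pi$ of $\PGL(2,\Z)$. For Theorem \ref{thm.A} the graph is a comb. We modify a Temperley-Lieb connection at the two ends of the comb, and the modifications are far enough apart that their coefficients need not commute. Using Selberg's theorem, we show that for suitable irreducible $\pi$ the connection $W_\pi\ov{W_\pi}$ has no small almost invariant subspace orthogonal to its trivial summand.

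This expansion property is used twice. It locates the relative central sequences of the limit subfactor in an abelian subalgebra, which every isomorphism must therefore respect; compare \cite{IS19} for single factors. It also makes the growth of the finite dimensional approximations an invariant of the fibers over that subalgebra, in the spirit of the work on profinite actions in \cite[Section 5]{OP10} and \cite{Io16}. From \cite{BV15} we take the idea of encoding $\Delta$ in an abelian subalgebra that the subfactor remembers, as well as the use of \cite{Aa87} to prescribe the fundamental group. As in \cite{BC25}, the standard invariant is identified through the small index classification.

\section{Preliminaries}\label{sec.prelim}

Our graphs are finite, connected and bipartite, without multiple edges. The vertices of the two classes are called \emph{lower} and \emph{upper}. We write $a\sim c$ for adjacency, $\delta$ for the norm of the graph and $w$ for a Perron-Frobenius eigenvector.

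We use Ocneanu's biunitary connections in the following form; see \cite[Chapter 11]{EK98} and \cite[Section 3]{AH99}. Let $G,G'$ be graphs of the same norm. A \emph{connection} $H$ from $G$ to $G'$ consists of finite dimensional Hilbert spaces $H_{ab}$, where $a\in G$ and $b\in G'$ are both lower or both upper, and of operators $u_{ab}^{cd}:H_{ab}\to H_{cd}$ for $a\sim c$, $b\sim d$, called \emph{cells}, such that
\begin{equation}\label{eq.biunitary}
u_{cd}^{ab}=\Bigl(\frac{w_aw_d}{w_bw_c}\Bigr)^{1/2}(u_{ab}^{cd})^*\quad\text{and}\quad
\bu_{ad}=(u_{ab}^{cd})_{c,b}:\bigoplus_{b\sim d}H_{ab}\to\bigoplus_{c\sim a}H_{cd}\;\;\text{is unitary.}
\end{equation}
We write $\dim H=\sum\dim H_{ab}$. The product of two connections has spaces $(HK)_{ab}=\bigoplus_xH_{ax}\ot K_{xb}$ and cells $\sum_{x\sim y}u_{ax}^{cy}\ot u_{xb}^{yd}$. The conjugate has spaces $\ov H_{ba}=\ov{H_{ab}}$, and its cell from $(b,a)$ to $(d,c)$ is the transpose of $u_{cd}^{ab}$. An automorphism of $G$ that preserves the two classes defines a connection on $G$, with one dimensional spaces along its graph. The identity gives the trivial connection $\one$. If $H\neq0$, the vectors
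$$\Omega_a=\bigoplus_x(w_x/w_a)^{1/2}\,1_{H_{ax}}\in\bigoplus_xH_{ax}\ot\ov{H_{ax}}$$
span a copy of $\one$ in $H\ov H$.

Let $H^\circ$ be the direct sum of the lower spaces of $H$. For lower pairs $(a,b)$, $(a_1,b_1)$ and an upper pair $(c,d)$ adjacent to both, we call
$$t^{cd}_{a_1b_1,ab}=(u_{a_1b_1}^{cd})^*\,u_{ab}^{cd}\in B(H^\circ)$$
the \emph{transfer operator from $(a,b)$ to $(a_1,b_1)$ through $(c,d)$}. The set of transfer operators is closed under adjoints. Those of a product are sums of tensor products of those of the factors. With $1_{ab}$ the projection onto $H_{ab}$, we get from \eqref{eq.biunitary} that
\begin{equation}\label{eq.transfer}
\sum_{c\sim a}t^{cd}_{ab,ab}=1_{ab}=\sum_{d\sim b}\frac{w_aw_d}{w_bw_c}\,t^{cd}_{ab,ab}\;,\qquad
\sum_{b_1\sim d}(t^{cd}_{a_1b_1,ab})^*\,t^{cd}_{a_1b_1,ab}=t^{cd}_{ab,ab}\;.
\end{equation}

For $T\in B(H^\circ)$, put $\partial(T)=\sum_t\|[t,T]\|_1$, where $t$ runs over the transfer operators and $\|\cdot\|_1$ is the trace class norm. We say that $H$ is \emph{$(\kappa,r)$-expanding} if
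$$\Tr(T)\leq\kappa\,\partial(T)\quad\text{for every positive $T\in B(H^\circ)$ of rank at most $r$.}$$
This property passes to subconnections. By compressing $T$ to the summands, one sees that it also passes to finite and infinite direct sums.

\begin{lemma}\label{lem.product}
There is a constant $C$, depending only on $G$, with the following property. If $H\neq0$ and $K$ are connections on $G$ and $K$ is $(\kappa,r)$-expanding, then $HK\ov H$ is $(C\kappa,\,r/(C\dim H)^2)$-expanding.
\end{lemma}
\begin{proof}
Conjugation reverses products and changes $\kappa$ by a bounded factor. So it suffices to treat $HK$, with rank bound $r/(C\dim H)$. Let $T\geq0$ act on $(HK)^\circ$. We write $\approx$ for equality up to $O(\partial(T))$ in trace class norm, with constants depending only on $G$.

For a lower pair, let $T_{ab}$ be the compression of $T$ to $(HK)_{ab}$. For an upper pair, choose $a\sim c$ and put $T_{cd}=\sum_{b\sim d}u_{ab}^{cd}T_{ab}(u_{ab}^{cd})^*$. Since $\sum_bu_{ab}^{cd}(u_{ab}^{cd})^*=1$, we have $T_{cd}\,u_{a_1b_1}^{cd}\approx u_{a_1b_1}^{cd}\,T_{a_1b_1}$ for all $a_1\sim c$ and $b_1\sim d$. For pairs of either kind, define positive operators on $K_{xb}$ by
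$$S_{xb}=\sum_a\frac{w_a}{w_x}\,(\Tr\ot\mathrm{id})\bigl(\text{compression of $T_{ab}$ to $H_{ax}\ot K_{xb}$}\bigr)\;.$$
For $a$ lower and $d$ upper, the unitary $\bu_{ad}$ of $HK$ equals $\beta\alpha$, where $\alpha=\bigoplus_x1\ot\bu^K_{xd}$ and $\beta=\bigoplus_y\bu^H_{ay}\ot1$. Hence
$$\alpha\Bigl(\bigoplus_{b\sim d}T_{ab}\Bigr)\alpha^*\approx\beta^*\Bigl(\bigoplus_{c\sim a}T_{cd}\Bigr)\beta\quad\text{on}\quad\bigoplus_{x\sim y}H_{ax}\ot K_{yd}\;.$$
Compress to a fixed $x$, take the trace over $H_{ax}$, multiply by $w_a/w_x$ and sum over $a$. The unitarity of $\bu^H_{cx}$ says that
$$\sum_{a\sim c}\frac{w_a}{w_x}\,u_{ax}^{cy}(u_{ax}^{cy_1})^*=\delta_{y,y_1}\frac{w_c}{w_y}\,1\;.$$
We therefore obtain $\bu^K_{xd}\bigl(\bigoplus_bS_{xb}\bigr)(\bu^K_{xd})^*\approx\bigoplus_yS_{yd}$. So the direct sum $S$ of the lower $S_{xb}$ satisfies $\partial(S)=O(\partial(T))$. Also $\Tr(T)=O(\Tr(S))$ and $\operatorname{rank}S=O(\dim H\cdot\operatorname{rank}T)$. The lemma follows.
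\end{proof}

We next recall the inclusion associated with a sequence $W_1,W_2,\ldots$ of nonzero connections on $G$; see \cite[Chapter 5]{JS97}, \cite[Chapter 11]{EK98} and, for nonstationary sequences, \cite{DGGJ22}. Put $H^0=\one$, $H^k=W_1\cdots W_k$ and
$$B_k=\bigoplus_{b\text{ lower}}B\Bigl(\bigoplus_aH^k_{ab}\Bigr)\;\subset\;A_k=\bigoplus_{d\text{ upper}}B\Bigl(\bigoplus_a\bigoplus_{b\sim d}H^k_{ab}\Bigr)\;.$$
The embedding $A_{k-1}\to A_k$ is $x\mapsto x\ot1$, conjugated by the unitaries $\bu_{ad}$ of $W_k$. On $B_{k-1}$ it is just $x\mapsto x\ot1$. We use the tracial state $\tau$ that gives the minimal projections in the summand of a vertex $v$ a trace proportional to $w_v$. These algebras form nondegenerate commuting squares, with limit $N\subset M$. A Pimsner-Popa basis $(m_i)$ of $A_0$ over $B_0$ is also one of $M$ over $N$, and $\sum m_im_i^*=\delta^2$. The number $\sum_aw_a\dim H^k_{ab}$ is proportional to $w_b$. So the traces of the minimal central projections of $A_k$ and $B_k$ are bounded below, independently of $k$.

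Weighting the summands by the square roots of the minimal traces, we identify $L^2(B_k)$ with $(H^k\ov{H^k})^\circ$. The inclusion $L^2(B_{k-1})\subset L^2(B_k)$ is then induced by $\one\subset W_k\ov{W_k}$. The matrix unit $f^c_{a_1a}$ of $A_0$ acts in the summand $y$ of $A_k$ with matrix entries $(u_{a_1b_1}^{cy})^*u_{ab}^{cy}$. Substituting this, one finds that the transfer operators of $H^k\ov{H^k}$ are
\begin{equation}\label{eq.dictionary}
t^{cd}_{a_1b_1,ab}(\xi)=\frac{\delta\sqrt{w_bw_{b_1}}}{w_d}\;E_N(f^c_{a_1a}\,\xi\,f^d_{bb_1})\;.
\end{equation}
We use this formula to let them act on all of $L^2(N)$.

A family of nonzero connections on $G$ is \emph{uniformly mixing} if there are $\eps>0$ and primitive directed graphs on the lower and on the upper vertices such that $\dim W_{ab}\geq\eps\dim W$ for every member $W$ and every directed edge $(a,b)$. The next lemma is a variant of Wenzl's irreducibility criterion \cite{We88}.

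\begin{lemma}\label{lem.irreducible}
If $G$ has an upper leaf and $(W_k)$ is uniformly mixing, then $N'\cap M=\C1$.
\end{lemma}
\begin{proof}
Let $z$ be central in $M$, and view $E_{A_k}(z)$ as a function on the upper vertices. Then $E_{A_{k-1}}(z)$ is obtained from $E_{A_k}(z)$ by the stochastic matrix whose row $c$ is proportional to $(w_d\dim(W_k)_{cd})_d$. Products of a fixed, sufficiently large number of consecutive matrices have entries bounded below, so they contract oscillations by a fixed factor. Thus $z$ is scalar and $M$ is a factor.

Let $x\in N'\cap M$, and let $z_k$ be the central projection of $A_k$ given by an upper leaf. Since $B_kz_k=A_kz_k$, we have $E_{A_k}(x)z_k=\alpha_kz_k$ with $\alpha_k\in\C$. Along a subsequence, $\alpha_k\to\alpha$ and $z_k\to\beta1$ weakly, with $\beta>0$. Then $\beta\|x-\alpha\|_2^2=\lim\|(x-\alpha)z_k\|_2^2=0$.
\end{proof}

We finally recall the Temperley-Lieb connection \cite[Chapter 11]{EK98}. Let $n\geq5$ and label the vertices of the Dynkin diagram $A_{n-1}$ by $1,\ldots,n-1$. Their weights are $[h]=\sin(h\pi/n)/\sin(\pi/n)$. The connection $Y$ goes from this graph to the same graph with the two classes exchanged. It has $Y_{ab}=\C$ if $|a-b|=1$, all other spaces zero, and
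$$u_{ab}^{cd}=\epsilon\,\delta_{b,c}+\ov\epsilon\,\delta_{a,d}\,\frac{\sqrt{[b][c]}}{[a]}\;,\qquad\epsilon=ie^{i\pi/2n}\;.$$
Its conjugate is given by the same formula. We write $Y^2=Y\ov Y$ and $Y^4=Y\ov YY\ov Y$. Their spaces have orthonormal bases of paths, and their cells commute with the Jones projections $e_i$ acting on paths. The ranges of $e_1$ and $1-e_1$ give $Y^2=\one\oplus U$. The space $U_{ab}$ is one dimensional if $|a-b|=2$ or $a=b\notin\{1,n-1\}$, and zero otherwise. We need two further facts.

\begin{enumerate}
\item[(TL1)] As a module over $e_1,e_2,e_3$, the space $Y^4_{ab}$ is the multiplicity free sum of the simple modules $\sT_j$, $j\in\{0,2,4\}$, with $|a-b|\leq j\leq\min(a+b,2n-a-b)-2$. These have dimensions $2,3,1$. A cell is nonzero on $\sT_j$ whenever $\sT_j$ occurs in both its source and its target. Indeed, it acts by a $6j$-symbol with one spin $\frac12$ (see \cite{KL94}), whose squared modulus is
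$$\frac{[\frac{a+d+j+1}2]\,[\frac{a+d-j-1}2]}{[a][d]}\;\;\text{if $c-a=d-b$,}\qquad\frac{[\frac{j+1+a-d}2]\,[\frac{j+1-a+d}2]}{[a][d]}\;\;\text{otherwise.}$$
The subconnection $U\ov U$ is the range of $(1-e_1)(1-e_3)$. It meets each $\sT_j$ in a line $L_j$, and the lines $L_0$ form the copy of $\one$ in $U\ov U$.
\item[(TL2)] For $2\leq a\leq n-4$, the four paths in $Y^4_{a,a+2}$ are indexed by the position of their only downward step. Here $e_i$ is the rank one projection onto a vector $v_i$ whose nonzero coordinates are those at positions $i$ and $i+1$. So $\sT_4=\bigcap\ker e_i$ is spanned by a unit vector $\zeta$ with four nonzero coordinates.
\end{enumerate}

\section{A rigidity theorem for inductive limits of connections}\label{sec.rigidity}

In this section we work under the following assumptions. They are verified in Sections \ref{sec.B} and~\ref{sec.A}.

\begin{assumptions}\label{assum}
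The graph $G$ has an upper leaf and norm $\delta>1$. We are given connections $W_{k,i}$ on $G$, for $k\geq1$ and $i\in\{0,1\}$. We put $W_k=W_{k,0}\oplus W_{k,1}$ and define $H^k$, $B_k\subset A_k$ and $N\subset M$ as in Section \ref{sec.prelim}. Let $K_k$ be the complement in $W_k\ov{W_k}$ of the two copies $\one\subset W_{k,i}\ov{W_{k,i}}$.
\begin{enumerate}
\item The family $(W_{k,i})$ is uniformly mixing.
\item We have $\dim(W_{k,1})_{ab}=2\dim(W_{k,0})_{ab}$ for all lower pairs $(a,b)$.
\item There is a $\kappa$ such that $H^{k-1}K_k\ov{H^{k-1}}$ is $(\kappa,\,k\dim B_{k-1})$-expanding for every $k$.
\end{enumerate}
\end{assumptions}

For $y\in\{0,1\}^k$, let $1_y\in B_k$ be the projection onto the summand $W_{1,y_1}\cdots W_{k,y_k}$ of $H^k$. By condition 2, these projections generate $D=L^\infty(X,\mu)$, where $X=\{0,1\}^\N$ and $\mu=(\frac13,\frac23)^\N$. The coordinate function $x_k\in B_k$ commutes with $A_{k-1}$ and is independent of it. So $\T^\N$ acts on $N\subset M$ by $\theta\mapsto\lim_k\Ad(\theta_1^{x_1}\cdots\theta_k^{x_k})$. The spectral subspaces $N^\gamma\subset M^\gamma$ are indexed by finitely supported integer sequences $\gamma$, and $M^\gamma$ is the closed linear span of the spaces $1_{y+\gamma}A_k1_y$. For $\gamma=0$ we get
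$$(D'\cap N\subset D'\cap M)=\int_X^\oplus(N_x\subset M_x)\,d\mu(x)\;,$$
where $N_x\subset M_x$ is associated with the sequence $(W_{k,x_k})_k$. By Lemma \ref{lem.irreducible}, every $N_x\subset M_x$ is an irreducible inclusion of II$_1$ factors.

Let $\Delta$ be an ergodic measure preserving automorphism of a standard nonatomic $\sigma$-finite measure space $(Z,\eta)$ with $\eta(Z)\geq1$. Let $v$ be the canonical unitary in $Q=L^\infty(Z)\rtimes_\Delta\Z$, and write $|\gamma|=\sum_k\gamma_k$. We define
$$\cN\subset\cM\subset M\ovt Q$$
as the weakly closed linear spans of the spaces $N^\gamma\ot L^\infty(Z)v^{|\gamma|}$ and $M^\gamma\ot L^\infty(Z)v^{|\gamma|}$. They are the fixed point algebras of a circle action on $N\ovt Q$ and $M\ovt Q$, and hence are injective. Put $\cD=L^\infty(X\times Z)\subset\cN$.

We call the partial transformations $(x,z)\mapsto(x+\gamma,\Delta^{|\gamma|}z)$ of $X\times Z$ \emph{moves}. Such a move multiplies $\mu\times\eta$ by $2^{|\gamma|}$. The graphs of the moves form an equivalence relation $\cR$, which is ergodic by the Hewitt-Savage law and the ergodicity of $\Delta$. The spectral measure class of the $\cD$-bimodule $L^2(\cN)$ is that of $\cR$. We have $\cD'\cap\cM=(D'\cap M)\ovt L^\infty(Z)$, and similarly for $\cN$. The irreducibility of the fibers gives $\cN'\cap\cM\subset\cD$, and then ergodicity gives $\cN'\cap\cM=\C1$.

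Choose a projection $p\in L^\infty(Z)$ of trace $1$ and put
$$S(\Delta,\eta)=(p\cN p\subset p\cM p)\;.$$
This is an irreducible subfactor, and it is hyperfinite by \cite{Co76}. It has the Pimsner-Popa basis $(m_i\ot p)$, so its index is $\delta^2$. Its isomorphism class does not depend on $p$.

\begin{theorem}\label{thm.tech}
Under Assumptions \ref{assum}, the subfactors $S(\Delta,\eta)$ have infinite depth. Moreover, $S(\Delta_1,\eta_1)\cong S(\Delta_2,\eta_2)$ if and only if there is a measure preserving isomorphism $\theta:(Z_1,\eta_1)\to(Z_2,\eta_2)$ with $\theta\circ\Delta_1=\Delta_2\circ\theta$.

Consequently, the subfactors $S(\Delta,\eta)$ satisfy statements 1 and 2 of Theorem \ref{thm.A}.
\end{theorem}

The proof uses condition 3 through the following two lemmas.

\begin{lemma}\label{lem.gap}
There is a constant $C$ such that $\|\xi-E_\cD(\xi)\|_2^2\leq C\sum_f\|[f,\xi]\|_2^2$ for all $\xi\in L^2(\cN)$, where $f$ runs over the matrix units of $A_0$.
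\end{lemma}
\begin{proof}
It suffices to prove the inequality for $\xi\in L^2(N)$, with $E_D$ in place of $E_\cD$. We can then tensor it with $L^2(Q)$ and use that $E_D\ot\mathrm{id}$ maps $\cN$ onto $\cD$.

The space $L^2(B_k)$ is the orthogonal sum of $B_{k-1}x_k$, $B_{k-1}(1-x_k)$ and $(H^{k-1}K_k\ov{H^{k-1}})^\circ$. On the first two summands, the transfer operators act as they do on $L^2(B_{k-1})$. By induction, $L^2(N)\ominus L^2(B_0\ot D)$ is $(\kappa,\dim B_0)$-expanding. Let $P$ be the projection onto this space.

Put $\eps=\max_f\|[f,\xi]\|_2$ and define $S:L^2(B_0)\to L^2(N)$ by $S(b)=P(b\xi)$. By \eqref{eq.dictionary}, we have $\|tS-St\|=O(\eps)$ for every transfer operator $t$. Hence
$$\|S\|_\HS^2=\Tr(SS^*)\leq\kappa\,\partial(SS^*)=O(\eps\,\|S\|_\HS)\;.$$
So $\|P\xi\|_2=O(\eps)$. The component of $\xi$ in $L^2(B_0\ot D)$ thus commutes with $A_0$ up to $O(\eps)$. Since $G$ is connected, $A_0'\cap B_0=\C1$, and this component lies at distance $O(\eps)$ from $L^2(D)$.
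\end{proof}

\begin{lemma}\label{lem.fibers}
Let $x,x'\in X$ and $\lambda>0$. If $(N_x\subset M_x)^\lambda\cong(N_{x'}\subset M_{x'})$, then $\gamma=x'-x$ has finite support and $\lambda=2^{|\gamma|}$.
\end{lemma}
\begin{proof}
Write $B_k(x)\subset A_k(x)$ for the approximating algebras of $N_x\subset M_x$. Fix an integer $r\geq\lambda$ and increasing projections $q_k\in M_r(\C)\ot B_k(x)$ whose limit $q$ satisfies $(\Tr\ot\tau)(q)=\lambda$. Identify $N_{x'}\subset M_{x'}$ with the corner of $M_r(\C)\ot(N_x\subset M_x)$ given by $q$. Put
$$F_k=q_k(M_r(\C)\ot B_k(x))q_k\;\subset\;C_k=q_k(M_r(\C)\ot A_k(x))q_k\;.$$
Since $N_x$ is a factor, the minimal central projections of $B_k(x)$ are asymptotically independent of $q$. Their traces are bounded below. It follows that $\dim F_k/\dim B_k(x)\to\lambda^2$. It also follows that an orthonormal basis $(\xi_i)$ of $F_k\subset L^2(N_{x'})$ satisfies $\sum\xi_i\xi_i^*=\sum\xi_i^*\xi_i=O(\dim F_k)$ in operator norm.

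Let $P_k$ be the projection of $L^2(N_{x'})$ onto $F_k$. Let $f,g$ be matrix units of $A_0\subset M_{x'}$, with expectations $f_k,g_k$ onto $C_k$. The map $\xi\mapsto E_{N_{x'}}(f_k\xi g_k)$ preserves $F_k$. So the map $t:\xi\mapsto E_{N_{x'}}(f\xi g)$ satisfies
$$\|(1-P_k)tP_k\|_\HS^2\leq\sum_i\|f\xi_ig-f_k\xi_ig_k\|_2^2\leq O(\dim F_k)\,\bigl(\|f-f_k\|_2^2+\|g-g_k\|_2^2\bigr)=o(\dim F_k)\;.$$
The same holds for $t^*$. As $[t,P_k]$ has rank at most $2\dim F_k$, we get $\partial(P_k)=o(\dim F_k)$.

The space $L^2(N_{x'})\ominus L^2(B_k(x'))$ is a direct sum of lower spaces of subconnections of $H^{j-1}K_j\ov{H^{j-1}}$, $j>k$. So it is $(\kappa,k\dim B_k)$-expanding. Since $\dim F_k\leq r^2\dim B_k$, the compression of $P_k$ to this space has trace $o(\dim F_k)$. Hence $\dim F_k\leq\dim B_k(x')+o(\dim F_k)$. Together with the same estimate for the inverse isomorphism, this gives
$$\lambda^2=\lim_k\frac{\dim B_k(x')}{\dim B_k(x)}=\lim_k4^{\gamma_1+\cdots+\gamma_k}\;,$$
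and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.tech}]
By Lemma \ref{lem.gap}, the algebra $(p\cM p)'\cap(p\cN p)^\omega$ is contained in $(\cD p)^\omega$, so it is abelian. A hyperfinite subfactor of finite depth is isomorphic to its tensor product with the hyperfinite II$_1$ factor \cite{Po94}. Therefore $S(\Delta,\eta)$ has infinite depth.

A conjugacy $\theta$ as in the theorem clearly induces an isomorphism of the subfactors. Conversely, assume that the subfactors are isomorphic and identify both with one inclusion $\mathsf N\subset\mathsf M$. It contains the two abelian subalgebras $D_i=\cD_ip_i=L^\infty(X_i)$, where $X_i\subset X\times Z_i$ is the support of $p_i$.

\emph{Step 1: corners of $D_1$ and $D_2$ are unitarily conjugate.} Let $\cR_1^{(k)}$ be the finite equivalence relation given by the moves with $\gamma$ supported in $\{1,\ldots,k\}$. An $\cR_1^{(k)}$-invariant function commutes with $M^\gamma\ot L^\infty(Z_1)v^{|\gamma|}$ for all these $\gamma$. So the $\cR_1^{(k)}$-invariant unitaries $h\in D_1$ asymptotically commute with each element of $\mathsf M$, uniformly in $h$ as $k\to\infty$. By Lemma \ref{lem.gap}, $\|h-E_{D_2}(h)\|_2\leq\eps_k$ for all such $h$, with $\eps_k\to0$.

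Let $\nu$ be the probability measure on $X_1\times X_2$ with $\int h_1\ot h_2\,d\nu=\tau(h_1h_2)$. Let $\nu_{\omega_2}$ be its conditional measures on $X_1$, and put $\widetilde\nu=\int\nu_{\omega_2}\times\nu_{\omega_2}\,d\omega_2$. For $h$ as above,
$$\int|h(\omega)-h(\omega')|^2\,d\widetilde\nu(\omega,\omega')=2\|h-E_{D_2}(h)\|_2^2\leq2\eps_k^2\;.$$
Let $h$ take independent random signs on the atoms of finer and finer partitions of $X_1/\cR_1^{(k)}$. Averaging gives $\widetilde\nu(\cR_1^{(k)})\geq1-\eps_k^2$. Hence almost every $\nu_{\omega_2}$ is carried by a single $\cR_1$-class, and so is atomic. By symmetry, the conditional measures in the other direction are atomic too.

By the Lusin-Novikov theorem, $\nu$ gives positive mass to the graph of a Borel bijection $\vartheta:Y_1\to Y_2$ between subsets $Y_i\subset X_i$. After shrinking these sets, the marginals of the restriction of $\nu$ to the graph are equivalent to the given measures on $Y_i$. Apply the spectral projection of this graph to the vector $1$ in the $D_1$-$D_2$-bimodule $L^2(\mathsf N)$, and take the polar part. We obtain a partial isometry $u\in\mathsf N$ with $hu=u\,(h\circ\vartheta^{-1})$ for all $h\in D_1$. The projections $q_1=uu^*$ and $q_2=u^*u$ satisfy $q_i\in D_i'\cap\mathsf N$, and $\lambda_i=E_{D_i}(q_i)$ has support $Y_i$.

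\emph{Step 2: construction of the conjugacy.} The map $\Ad u^*$ carries $D_1q_1\subset q_1\mathsf Nq_1\subset q_1\mathsf Mq_1$ onto $D_2q_2\subset q_2\mathsf Nq_2\subset q_2\mathsf Mq_2$. This has three consequences.
\begin{itemize}
\item The central support of $q_i$ in $D_i'\cap\mathsf N$ is $1_{Y_i}$. So the $D_i$-bimodule $q_iL^2(\mathsf N)q_i$ has the spectral measure class of $\cR_i|_{Y_i}$. Hence $\vartheta$ is an isomorphism of $\cR_1|_{Y_1}$ onto $\cR_2|_{Y_2}$.
\item Take the relative commutants of $D_iq_i$ and disintegrate. For a.e.\ $\omega=(x,z)\in Y_1$ with $\vartheta(\omega)=(x',z')$, we get $(N_x\subset M_x)^{\lambda_1(\omega)}\cong(N_{x'}\subset M_{x'})^{\lambda_2(\vartheta(\omega))}$. By Lemma \ref{lem.fibers}, $x'=x+\gamma$ with $\gamma$ finitely supported, and $\lambda_1(\omega)/\lambda_2(\vartheta(\omega))=2^{|\gamma|}$. We shrink $Y_1$ so that $\gamma$ is constant.
\item The trace is preserved, so $\vartheta$ sends $\lambda_1\,d(\mu\times\eta_1)$ to $\lambda_2\,d(\mu\times\eta_2)$. Thus $\vartheta$ multiplies the measure by $2^{|\gamma|}$.
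\end{itemize}
After composing $\vartheta$ with the move given by $-\gamma$, we may assume that it preserves both the measure and the $X$-coordinate.

Each $\cR_i$-class projects bijectively onto a tail equivalence class in $X$. By ergodicity, $\vartheta$ therefore extends uniquely to a measure preserving isomorphism $X\times Z_1\to X\times Z_2$ of the form $(x,z)\mapsto(x,\theta_x(z))$ that commutes with all moves. This means that $\theta_{x+\gamma}\circ\Delta_1^{|\gamma|}=\Delta_2^{|\gamma|}\circ\theta_x$. Taking $|\gamma|=0$ and using the Hewitt-Savage law, we find that $\theta_x=\theta$ is essentially independent of $x$. Taking $|\gamma|=1$ gives $\theta\circ\Delta_1=\Delta_2\circ\theta$.

\emph{Step 3: statements 1 and 2.} Statement 2 is the case where $\eta$ is a probability measure. If $\eta$ is infinite, then $S(\Delta,\eta)^\lambda\cong S(\Delta,\lambda^{-1}\eta)$. So the relative fundamental group of $S(\Delta,\eta)$ consists of the factors by which the nonsingular automorphisms commuting with $\Delta$ scale $\eta$. By \cite[Theorem 4.3]{Aa87}, every group in $\cS$ is of this form for some ergodic $\Delta$. This gives statement 1.
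\end{proof}

\section{An expansion lemma and the proof of Theorem \ref{thm.B}}\label{sec.B}

The group $\Gamma=\PGL(2,\Z)$ is generated by the involutions
$$s=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad l=\begin{pmatrix}-1&0\\0&1\end{pmatrix},\quad m=\begin{pmatrix}-1&1\\0&1\end{pmatrix},$$
which satisfy $sl=ls$ and $(sm)^3=1$. Let $\Gamma_0$ be the commutator subgroup of $\PSL(2,\Z)=\langle sl\rangle*\langle sm\rangle$. It is a congruence subgroup of level $6$. The relations show that $\Gamma_0$ is contained in the normal closure of each of the elements $s$, $ml$ and $sl$.

From now on, $p$ denotes a prime with $p\geq13$ and $p\equiv1\pmod4$. Reduction modulo $p$ maps both $\Gamma$ and $\Gamma_0$ onto $\PSL(2,\F_p)$. By the character table of this group, its nontrivial irreducible representations have dimension at least $p/2$, and their characters are $O(\sqrt p)$ away from the identity. We fix irreducible representations $\pi_{p,0}$ and $\pi_{p,1}$ of dimensions $(p+1)/2$ and $p+1$, and view them as representations of $\Gamma$.

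By Selberg's theorem (see \cite{Se65} and \cite[Chapter 4]{Lu94}), there are a finite set $\Phi\subset\Gamma_0$ and a constant $C$ such that
\begin{equation}\label{eq.selberg}
\|\xi-P\xi\|\leq C\max_{g\in\Phi}\|\rho(g)\xi-\xi\|
\end{equation}
for every $p$, every unitary representation $\rho$ of $\PSL(2,\F_p)$ and every vector $\xi$. Here $P$ is the projection onto the fixed vectors. If $\rho$ is finite dimensional and has no nonzero fixed vectors, it follows that
\begin{equation}\label{eq.lowrank}
\|S\|_\HS\leq2C\max_{g\in\Phi}\|[\rho(g),S]\|_\HS\quad\text{for every operator $S$ of rank at most $p/8$.}
\end{equation}
Indeed, the projection $S_0$ of $S$ onto the commutant of $\rho$ satisfies $\|S_0\|\leq(2/p)^{1/2}\|S_0\|_\HS$. So $\|S_0\|_\HS^2\leq\|S\|_1\|S_0\|\leq\frac12\|S\|_\HS\|S_0\|_\HS$, and we apply \eqref{eq.selberg} to $\Ad\rho$.

By a \emph{$\Gamma$-family} we mean a family of connections $W_\pi$ on $G$, indexed by the finite dimensional unitary representations $(\pi,\cH_\pi)$ of $\Gamma$, with the following two properties. The lower spaces are $\cW_{ab}\ot\cH_\pi$ for fixed spaces $\cW_{ab}$. The transfer operators are the images under $\pi$ of fixed elements of $B(\bigoplus\cW_{ab})\ot\C[\Gamma]$.

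Given a $\Gamma$-family, put $\cP_{ab}=\bigoplus_x\cW_{ax}\ot\ov{\cW_{bx}}$ and $\cP=\bigoplus\cP_{ab}$. Define $\Omega_a\in\cP_{aa}$ as in Section \ref{sec.prelim}. The transfer operators of $W_\pi\ov{W_{\pi'}}$ are the images under $\pi\ot\ov{\pi'}$ of fixed elements of $B(\cP)\ot\C[\Gamma\times\Gamma]$, which we also call transfer operators. They generate a unital C$^*$-algebra
$$\cA\subset B(\cP)\ot C^*(\Gamma\times\Gamma)\;.$$
As $\Gamma$ is residually finite, algebraic identities such as \eqref{eq.transfer} that hold for all $\pi,\pi'$ also hold in $\cA$. For a unit vector $v\in\cP$, we write $\cA_v=\{z\mid vv^*\ot z\in\cA\}$. We call $v$ \emph{active} if $\cA_v$ contains $\Gamma_0\times\{1\}$.

\begin{definition}\label{def.residual}
Let $\cH$ be a unitary representation of $\Gamma\times\Gamma$ without nonzero $(\Gamma_0\times\{1\})$-fixed vectors. A closed $\cA$-invariant subspace $\cE=\bigoplus\cE_{ab}$ of $\cP\ot\cH$ is \emph{residual} if
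\begin{enumerate}
\item $\cE$ is orthogonal to $v\ot\cH$ for every active vector $v$;
\item $\cE$ contains no nonzero vector $\Omega_a\ot\xi$ with $\xi$ fixed by all $(g,g)$, $g\in\Gamma_0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem.expansion}
Let $(W_\pi)$ be a $\Gamma$-family on a graph of norm greater than $1$ with an upper leaf. Assume that the $W_{\pi_{p,i}}$, for $p$ large, are uniformly mixing, and that every residual subspace is zero. Then there are primes $p_k$ such that $W_{k,i}=W_{\pi_{p_k,i}}$ satisfy Assumptions \ref{assum}.
\end{lemma}
\begin{proof}
Put $\pi_p=\pi_{p,0}\oplus\pi_{p,1}$ and $W(p)=W_{\pi_{p,0}}\oplus W_{\pi_{p,1}}$. Let $K(p)$ be the complement of the two copies of $\one$ in $W(p)\ov{W(p)}$. It suffices to prove the following statement.
\begin{equation}\label{eq.goal}
\text{There is a $\kappa$ such that, for every $r$, $K(p)$ is $(\kappa,r)$-expanding for all large $p$.}
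\end{equation}
Indeed, conditions 1 and 2 of \ref{assum} hold for any large primes, and \eqref{eq.goal} and Lemma \ref{lem.product} let us choose the $p_k$ inductively so that condition 3 holds.

Suppose that \eqref{eq.goal} fails. We find primes $p_k$ and positive operators $T_k$ on $K(p_k)^\circ$, of trace $1$ and rank at most $p_k/8$, with $\partial(T_k)\to0$. Let $\cH_k$ be the space of $\pi_{p_k}\ot\ov{\pi_{p_k}}$. By Schur's lemma, $K(p_k)^\circ$ is the orthogonal complement in $\cP\ot\cH_k$ of the vectors $\Omega_a\ot\xi$ with $\xi$ fixed by the diagonal copy of $\Gamma$. Put $S_k=T_k^{1/2}$. By the Powers-St{\o}rmer inequality, $\|[z,S_k]\|_\HS\to0$ for all $z\in\cA$.

Let $\cH$ be the Hilbert space ultraproduct of the spaces of Hilbert-Schmidt operators from $\cP\ot\cH_k$ to $\cH_k$, on which $\Gamma\times\Gamma$ acts by left multiplication. The sequence $(S_k)$ defines a unit vector $S\in\cP\ot\cH$. We reach a contradiction by showing that $\cE=\ov{\cA S}$ is residual.

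By \eqref{eq.selberg}, $\cH$ has no nonzero $(\Gamma_0\times\{1\})$-fixed vectors. Again by \eqref{eq.selberg}, a vector $\xi\in\cH$ fixed by the diagonal copy of $\Gamma_0$ is represented by a sequence of vectors fixed by the diagonal copy of $\Gamma$. So $\Omega_a\ot\xi$ is orthogonal to $\cE$. Finally, let $v$ be active and put $f=vv^*\ot1\in\cA$. The operators $fS_kf$, viewed on $\cH_k$, asymptotically commute with $\Gamma_0\times\{1\}$. By \eqref{eq.lowrank}, $\|fS_kf\|_\HS\to0$. For $z\in\cA$ we have $\|fzS_k-fS_kfz\|_\HS\to0$, so that $fzS=0$. Thus $f\cE=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
Take $n=5$ and write $\phi=[2]=(1+\sqrt5)/2$. Consider the connection $U$ on the Dynkin diagram $A_4$, with lower vertices $1,3$. Its nonzero upper spaces are $U_{24}$, $U_{22}$ and $U_{42}$. We put
$$g_{24}=s\;,\quad g_{22}=l\;,\quad g_{42}=m\;.$$
Let $G$ be obtained by replacing each upper vertex $c$ by two copies $c^+,c^-$ with the same neighbors. Then $\delta^2=2\phi^2=3+\sqrt5$, and $4^\pm$ are upper leaves. For $i,j\in\{\pm1\}$, define
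$$(W_\pi)_{ab}=U_{ab}\ot\cH_\pi\;,\qquad(W_\pi)_{c^id^j}=U_{cd}\ot\ker(\pi(g_{cd})-ij)\;.$$
The cell from $(a,b)$ to $(c^i,d^j)$ is the cell of $U$ tensored with $\frac12(1+ij\,\pi(g_{cd}))$. For fixed $i$, or fixed $j$, the two eigenspaces add up to $\cH_\pi$. So \eqref{eq.biunitary} holds, and $(W_\pi)$ is a $\Gamma$-family. By the character bound, the eigenspaces for $\pi_{p,i}$ have asymptotically half the total dimension. This gives uniform mixing.

We show that a residual subspace $\cE$ is zero. We have $\cP_{11}=L_0$, $\cP_{13}=L_2$, $\cP_{31}=L_2$ and $\cP_{33}=L_0\oplus L_2$. In terms of the cells $u$ of $U\ov U$, the transfer operators through $(c^i,d^j)$ are
$$\tfrac12\,(u_{a_1b_1}^{cd})^*\,(1+ij\,R_{cd})\,u_{ab}^{cd}\;,\quad\text{where $R_{cd}$ acts on $U_{cy}\ot\ov{U_{dy}}$ as $(g_{cy},g_{dy})$.}$$
So $\cA$ contains all operators $u^*u$ and $u^*R_{cd}u$. By (TL1), it contains the projections onto $L_0,L_2\subset\cP_{33}$, and isometries of each $\cP_{ab}$ into $\cP_{33}$. It also contains, on $\cP_{33}$, all matrix entries of the $R_{cd}$ with respect to $L_0$ and $L_2$. Now $R_{44}=(m,m)$ acts on $L_0$, and $R_{42}=(m,l)$ acts on $L_2$. On $L_0\oplus L_2$ we have
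$$R_{22}=\begin{pmatrix}\phi^{-1}(l,l)+\phi^{-2}(s,s)&\phi^{-3/2}\bigl((l,l)-(s,s)\bigr)\\[0.5ex]\phi^{-3/2}\bigl((l,l)-(s,s)\bigr)&\phi^{-2}(l,l)+\phi^{-1}(s,s)\end{pmatrix}.$$
The involutions $s$ and $l$ commute, and the four numbers $\pm\phi^{-1}\pm\phi^{-2}$ are distinct. So each diagonal entry generates both $(s,s)$ and $(l,l)$.

For a unit vector $v\in L_2\subset\cP_{33}$, the algebra $\cA_v$ thus contains $(s,s)$, $(l,l)$ and $(m,l)$. The group they generate contains $(ml,1)$ and projects onto the first copy of $\Gamma$. So it contains $\Gamma_0\times\{1\}$, and $v$ is active. Hence $\cE_{33}=\Omega_3\ot\cE'$ for a closed subspace $\cE'\subset\cH$. This subspace is invariant under $(s,s)$, $(l,l)$ and $(m,m)$, and it is annihilated by $(l,l)-(s,s)$. Therefore the normal closure of $sl$ in the diagonal copy of $\Gamma$ acts trivially on $\cE'$. It follows that $\cE'=0$, and then $\cE=0$.

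By Lemma \ref{lem.expansion}, Theorem \ref{thm.tech} applies. It remains to identify the standard invariant. Let $C_k\subset A_k$ consist of the elements whose components at $c^+$ and $c^-$ are equal. Then $B_k\subset C_k\subset C_{k+1}$, and these are the commuting squares of the connections $U\ot\cH_\pi$. So $C_0$ and $\cN$ generate an intermediate subfactor of $\cN\subset\cM$, of index $\phi^2$ over $\cN$ and of index $2$ in $\cM$. By \cite{Li15}, an irreducible composition of an $A_3$ and an $A_4$ subfactor either has finite depth or has the Fuss-Catalan standard invariant. Our subfactors have infinite depth, so they are Fuss-Catalan.

Finally, the basic construction exchanges this invariant with its dual. It commutes with amplification and is injective on isomorphism classes, by the uniqueness of the downward basic construction \cite{PP86}. So the theorem holds for both invariants.
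\end{proof}

\section{Proof of Theorem \ref{thm.A}}\label{sec.A}

Fix $n\geq7$. Let $G$ be the comb obtained from the Dynkin diagram $A_{n-1}$ by attaching a new leaf $h'$ to every even vertex $h$. The even vertices are the lower ones. Define $G'$ in the same way with the odd vertices. Both graphs satisfy $\delta^2=1+[2]^2=1+4\cos^2(\pi/n)$. The weights are $[h]$ at a lower vertex $h$, $[h]/\delta$ at $h'$, and $[2][c]/\delta$ at an unprimed upper vertex $c$.

The connection $Y$ extends to a connection from $G$ to $G'$. We put $Y_{a'b'}=Y_{ab}$, take the identity as the cell from $(a,b)$ to $(a',b')$, and let the spaces with exactly one primed index be zero. We still have $Y\ov Y=\one\oplus U$.

Let $\sigma$ be the automorphism of $G$ that exchanges the leaves $1$ and $2'$. Let $\widetilde\sigma$ exchange the leaves $n-1$ and $(n-2)'$. It is an automorphism of $G$ if $n$ is even, and of $G'$ if $n$ is odd. For a finite dimensional unitary representation $\pi$ of $\Gamma$, an involution $g$ and $i\in\{0,1\}$, write $\cH_g^i=\ker(\pi(g)-(-1)^i)$. Since $s$ and $l$ commute, the spaces $\cH_s^i\cap\cH_l^j$ add up to $\cH_\pi$. Put
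$$U_\pi=\bigoplus_{i,j}\sigma^iU\sigma^j\ot(\cH_s^i\cap\cH_l^j)\;,$$
and define three connections on $G$ by the following table.
$$\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c|c}
&W^0&W^{\rm left}&W^{\rm right}\\\hline
n\text{ even}&U\ot\cH_\pi&U_\pi&\bigoplus_jU\widetilde\sigma^j\ot\cH_m^j\\
n\text{ odd}&Y\ov Y\ot\cH_\pi&\bigl(\bigoplus_i\sigma^i\ot\cH_m^i\bigr)\oplus U_\pi&Y\widetilde\sigma\ov Y\ot\cH_\pi
\end{array}$$
The three connections have the same lower spaces. We say that two of them agree at an upper pair $(c,d)$ if they have the same space there and the same cells into it. Then $W^{\rm left}$ agrees with $W^0$ whenever $c,d\notin\{1,2'\}$. Since $n\geq7$, $W^{\rm right}$ agrees with $W^0$ whenever $c$ or $d$ is one of the neighbors $1,2',3$ of the vertex $2$.

We define $W_\pi$ by using $W^{\rm left}$ at the upper pairs with $c$ or $d$ in $\{1,2'\}$, and $W^{\rm right}$ at all other upper pairs. If one of the two indices of $\bu_{ad}$ belongs to $\{1,2,2'\}$, this matrix is the same for $W_\pi$ as for $W^{\rm left}$. Otherwise it is the same as for $W^{\rm right}$. So $W_\pi$ is a connection, and $(W_\pi)$ is a $\Gamma$-family. Note that $m$ is not required to commute with $s$ or $l$.

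For $\pi=\pi_{p,i}$ and $p$ large, the character bound shows that every nonzero space of $W_\pi$ has dimension at least $\frac15\dim\pi$. The nonzero spaces join, in both directions, consecutive lower vertices, consecutive unprimed upper vertices and consecutive primed vertices. The one exception is that, for $n$ odd, $(n-1)'$ is joined to $n-2$ instead of $(n-3)'$. They also join $2'$ and $3$, and there are loops at $2$ and $3$. So these connections are uniformly mixing.

To apply Lemma \ref{lem.expansion}, we need some elements of $\cA$. We have $\cP_{ab}=Y^4_{ab}$ for $n$ odd, and $\cP_{ab}=(U\ov U)_{ab}\subset Y^4_{ab}$ for $n$ even. A cell of $W_\pi\ov{W_{\pi'}}$ sends a lower path $(h_0,\ldots,h_4)$ to a linear combination of upper paths running alongside it. On unprimed stretches it is given by the cells of $Y$, and on primed stretches it copies the lower path. An upper path \emph{switches} between the two kinds of stretches only where $\sigma$ or $\widetilde\sigma$ is applied:
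\begin{itemize}
\item between $1$ and $2'$ at times $0,2,4$, as prescribed by $W^{\rm left}$ on each half of the path;
\item for $n$ even, between $n-1$ and $(n-2)'$ at time $2$, on the subspace where $(m,m)=-1$;
\item for $n$ odd, between $n-1$ and $(n-2)'$ whenever it reaches one of them at time $1$ or $3$.
\end{itemize}
We call the transfer operators of $Y^4$, restricted to $\cP$, \emph{untwisted}. They preserve the modules $\sT_j$, or the lines $L_j$ if $n$ is even, and (TL1) tells on which of these they are nonzero. For odd $c$ with $3\leq c\leq n-5$, no upper path from $c$ to $c+2$ can switch. So the transfer operators through $(c,c+2)$ are untwisted.

The conjugate of $W_\pi\ov{W_{\pi'}}$ is $W_{\pi'}\ov{W_\pi}$. So $\cA$ is preserved by the antilinear automorphism that reverses paths and exchanges the two copies of $\Gamma$. We refer to this as \emph{symmetry}.

For $c\sim a$, we write $P_c$ for the transfer operator from $(a,b)$ to itself through $(c,b')$. Since $b'$ is a leaf, the $P_c$ are orthogonal projections with sum $1_{ab}$. They record where an upper path starts, given that it ends in $b'$, and are computed by following it backwards. Put
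$$q=\tfrac12\bigl(1-(l,l)\bigr)\qquad\text{and}\qquad J=P_{2'}-P_1\;\;\text{on}\;\;\cP_{24}\;.$$
Let $\eps_1,\eps_2$ be an orthonormal basis of the span of $(2,1,2,3,4)$ and $(2,3,2,3,4)$, with $\eps_1$ in the range of $e_1$. Put $\eps_3=(2,3,4,3,4)$ and $\eps_4=(2,3,4,5,4)$. Then $J$ is diagonal in this basis, with entries
\begin{equation}\label{eq.J}
J_1=(m,l)\;,\quad J_2=(s,1)(1-q)\;,\quad J_3=(s,1)\;,\quad J_4=\begin{cases}(s,1)&\text{if }n\geq8,\\0&\text{if }n=7.\end{cases}
\end{equation}
For $n$ even, this is to be restricted to $\cP_{24}\subset\operatorname{span}(\eps_2,\eps_3,\eps_4)$.

To check \eqref{eq.J}, follow the upper path backwards from $4'$. Over $\eps_1$ and $\eps_2$, the second half delivers it at $2'$ or $1$, according to the sign of $(1,l)$. The first half of $\eps_1$ lies in the summand $\one$, which contributes the sign of $(m,1)$. The first half of $\eps_2$ lies in $U_\pi$. If $(l,l)=1$, the path stays primed until time $0$, where $(s,1)$ decides between $2'$ and $1$. If $(l,l)=-1$, it runs through $U_{31}$ and starts in $3$. Over $\eps_3$, and over $\eps_4$ when $n\geq8$, only the switch at time $0$ is met. For $n=7$, the path over $\eps_4$ switches from $5'$ to $6$ at time $3$, and so starts in $3$.

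\begin{lemma}\label{lem.offdiagonal}
Every residual subspace $\cE$ satisfies $\cE_{ab}=0$ for all $a\neq b$.
\end{lemma}
\begin{proof}
We first show that $\cE_{24}=0$, and that $\cA$ contains an isometry $\cP_{26}\to\cP_{24}$ and a unitary $\cP_{24}\to\cP_{42}$. If $n\geq8$, the untwisted operator from $(2,6)$ to $(2,4)$ through $(3,5)$ is a nonzero multiple of the isometry onto $\C\zeta$. In particular, $\zeta\zeta^*\in\cA$ in this case.

\emph{The case where $n$ is even.} The algebra $\cA$ contains the projections onto the two lines in $\cP_{24}=L_2\oplus L_4$. The untwisted operators through $(3,5)$ and then through $(5,3),\ldots,(n-3,n-5)$ give invertible maps in $\cA$ from $\cP_{24}$, via $\cP_{44}$, to $\cP_{42}$ and to $\cP_{n-2,n-4}$. These maps preserve $L_2$ and $L_4$. On $\cP_{n-2,n-4}$, the operator $P_{n-3}$ is the projection onto the line where $h_2=n-2$, tensored with $\frac12(1-(m,m))$.

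Each of the planes $\cP_{24}$ and $\cP_{n-2,n-4}$ has an orthonormal basis indexed by $h_2$. By (TL2), both coordinates of $L_4$ in this basis are nonzero, and then the same holds for $L_2$. Let $v\in\cP_{24}$ be a unit vector in $L_2$ or $L_4$. Compressing $P_{n-3}$ gives $(m,m)\in\cA_v$. By \eqref{eq.J}, we have $v^*J^2v=1-\alpha q$ and $v^*Jv=(s,1)(1-\alpha q)$ with $0<\alpha<1$. So $\cA_v$ also contains $(l,l)$ and $(s,1)$. It therefore contains $(g,1)$ for every $g$ in the normal closure of $s$. Hence $v$ is active, and $\cE_{24}=0$.

\emph{The case where $n$ is odd.} Let $\rho\in\cP_{n-5,n-3}$ be the path $(n-5,n-4,n-3,n-2,n-3)$. We claim that $\cA$ contains a unitary module map $\cP_{24}\to\cP_{n-5,n-3}$, the isometry $\zeta:\cP_{26}\to\cP_{24}$, and the projection $\rho\rho^*$. For $n\geq9$, the module map comes from the untwisted operators through $(3,5),\ldots,(n-6,n-4)$, and $\rho\rho^*=P_{n-4}$.

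For $n=7$, the module map is the identity and $\rho=\eps_4$. Apart from the switch at time $0$, there are two upper paths from $\{1,2'\}$ to $5$. They are $(1,2,3,4,5)$ and $(2',3',4',5'|6,5)$, where the bar marks a switch. So the sum and the difference of the transfer operators from $(2,6)$ to $(2,4)$ through $(1,5)$ and through $(2',5)$ are
$$z_+=(\alpha\zeta+\beta\rho)\ot1\qquad\text{and}\qquad z_-=(\alpha\zeta-\beta\rho)\ot(s,1)\;.$$
Here we identify $\cP_{26}$ with $\C$. We have $\alpha\neq0$ by (TL1), and $\beta\neq0$ because it is a product of nonzero cells of $Y$. Write $\zeta=\sum\zeta_i\eps_i$, so that $\zeta_1=0$ and $\zeta_3\neq0$. By \eqref{eq.J},
$$z_+^*Jz_+=|\alpha|^2\,(s,1)\,\bigl(|\zeta_2|^2(1-q)+|\zeta_3|^2\bigr)\;.$$
This element is invertible with polar part $(s,1)$. Hence $z_-\,(s,1)\in\cA$. So $\zeta$ and $\rho$, viewed as maps $\cP_{26}\to\cP_{24}$, belong to $\cA$. This proves the claim.

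Next consider the transfer operator from $(n-5,n-3)$ to $(n-3,n-3)$ through $(n-4,n-2)$. It differs from the untwisted one only in that the contribution of the upper path $(n-4,n-3,n-2,n-1,n-2)$ is missing. In $\cP_{n-5,n-3}$, only $\rho$ runs alongside this path. The transfer operator through $(n-4,(n-3)')$, multiplied on the right by $\rho\rho^*$, is the contribution of the single upper path
$$\bigl(n-4,\;n-3,\;n-2,\;n-1\,|\,(n-2)',\;(n-3)'\bigr)\;.$$
The two contributions involve the same cells in the first three steps. In the last step, every lower path involved goes from $n-2$ to $n-3$. So the first contribution is a scalar multiple of the second, and the untwisted operator belongs to $\cA$.

By (TL1), its polar part is a module isometry of $\cP_{n-5,n-3}$ onto $\sT_2\oplus\sT_4\subset\cP_{n-3,n-3}$. Using symmetry, we can thus identify $\cP_{24}$, $\cP_{n-5,n-3}$, $\cP_{n-3,n-5}$ and $\cP_{42}$ through unitary module maps in $\cA$. By (TL2), the vectors $\zeta$ and $\rho$ span the plane $\ker e_1\cap\ker e_2$ and are not orthogonal. So $\cA$ contains all operators on this plane. By symmetry, it contains all operators on $\ker e_2\cap\ker e_3$. The two planes meet in $\C\zeta$ and span $\ker e_2$. We conclude that
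$$B(\ker e_2)\ot1\subset\cA\;,\quad\text{where}\quad\ker e_2=v_2^\perp\subset\cP_{24}\;.$$

The vector $v_2$ is a linear combination of $\eps_1,\eps_2,\eps_3$ with three nonzero coefficients. For $\{i,j,k\}=\{1,2,3\}$, choose nonzero vectors $y\in\operatorname{span}(\eps_i,\eps_j)$ and $y_1\in\operatorname{span}(\eps_i,\eps_k)$ orthogonal to $v_2$. Then $y^*Jy_1$ is a nonzero multiple of $J_i$. So for every unit vector $v\in v_2^\perp$, the algebra $\cA_v$ contains $J_1,J_2,J_3$, and hence the group
$$\Sigma=\langle(m,l),\,(s,1),\,(l,l)\rangle\;.$$
This group projects onto $\Gamma$ in the first coordinate and onto an abelian group in the second. So $[\Sigma,\Sigma]=[\Gamma,\Gamma]\times\{1\}$, and $v$ is active.

It follows that $\cE_{24}=v_2\ot\cE'$ for a closed subspace $\cE'\subset\cH$. Invariance under $J$ gives $J_1\xi=J_2\xi=J_3\xi\in\cE'$ for all $\xi\in\cE'$. So $\Sigma$ preserves $\cE'$ and acts on it through a group of order at most $2$. Then $\Gamma_0\times\{1\}$ acts trivially on $\cE'$, and $\cE_{24}=0$.

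\emph{End of the proof.} In both cases we now have $\cE_{24}=\cE_{26}=\cE_{42}=0$. By symmetry, $\cA$ contains an isometry $\cP_{62}\to\cP_{42}$, so that also $\cE_{62}=0$. Suppose that $\cE_{ab}\neq0$ with $2<a<b$. Applying \eqref{eq.transfer} with $c=a-1$ and $a_1=a-2$, we find $b_1\geq b-2$ with $\cE_{a-2,b_1}\neq0$. Repeating this, we arrive at $\cE_{2b}\neq0$ for some $b>2$. This is impossible, because $\cP_{2b}=0$ for $b>6$. The case $a>b$ is symmetric.
\end{proof}

\begin{lemma}\label{lem.diagonal}
Every residual subspace $\cE$ is zero.
\end{lemma}
\begin{proof}
Let $a,a_1$ be consecutive lower vertices, with common neighbor $c$. By Lemma \ref{lem.offdiagonal} and the last identity of \eqref{eq.transfer}, $t^{cd}_{aa,aa}$ vanishes on $\cE_{aa}$ for every $d\neq c$. In particular, $P_c\cE_{aa}=0$. By \eqref{eq.transfer} again, the transfer operator through $(c,c)$ maps $\cE_{aa}$ injectively into $\cE_{a_1a_1}$. The same holds for its adjoint, so it has dense range. It therefore suffices to prove that $\cE_{44}=0$.

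We first show that $\cE_{44}=\Omega_4\ot\cE'$ for a closed subspace $\cE'\subset\cH$. Let $n$ be odd. On $\cP_{n-1,n-1}$ we have $P_{n-2}=1-e_2$. Indeed, followed backwards, the upper path switches to $n-1$ at time $3$, and it switches back at time $1$ exactly on the range of $e_2$. This range is $\C\Omega_{n-1}$, so $\cE_{n-1,n-1}=\Omega_{n-1}\ot\cE'$. For $c\geq5$, the transfer operators through $(c,c)$ are those of $V\ov V$ with $V=Y\widetilde\sigma\ov Y$. They send $\Omega_{c+1}\ot\xi$ to $\Omega_{c-1}\ot\xi$. Hence $\cE_{44}=\Omega_4\ot\cE'$.

Let $n$ be even. The untwisted operator from $(4,4)$ to $(2,4)$ through $(3,5)$ has kernel $L_0=\C\Omega_4$, so again $\cE_{44}=\Omega_4\ot\cE'$. The operators through $(c,c)$ with $5\leq c\leq n-5$ are untwisted, so $\cE_{n-4,n-4}=\Omega_{n-4}\ot\cE'$. On $\cP_{n-4,n-4}$, the operator $P_{n-3}$ is the projection onto the path with $h_2=n-2$, tensored with $\frac12(1-(m,m))$. So for $n$ even, $(m,m)$ acts trivially on $\cE'$.

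For either parity, the projection $P_3$ on $\cP_{44}$ dominates the projection onto $(4,3,2,3,4)$, tensored with $q$. This path has a nonzero coefficient in $\Omega_4$. So $(l,l)$ acts trivially on $\cE'$. On the range of $1-q$, the two switches at time $2$ cancel for upper paths from $3$ to $3$. The transfer operator through $(3,3)$ therefore sends $\Omega_4\ot\xi$ to $\Omega_2\ot\xi$ for $\xi\in\cE'$. Hence $\cE_{22}=\Omega_2\ot\cE'$.

Finally, apply the operator $P_{2'}-P_1$ of $\cP_{22}$ to $\Omega_2\ot\xi$, with $\xi\in\cE'$. This only involves $W^{\rm left}$. On the component of $\Omega_2$ in $U\ov U$, it acts by $(s,s)$. For $n$ odd, $\Omega_2$ also has a nonzero component in $\one\ov\one$, on which it acts by $(m,m)$. Since $\cE_{22}$ is invariant, $(s,s)$ preserves $\cE'$ and, for $n$ odd, agrees on it with $(m,m)$. In both cases, the diagonal copy of $\Gamma$ preserves $\cE'$ and acts on it through an abelian group. By condition 2 of Definition \ref{def.residual}, $\cE'=0$.
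\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
An irreducible subfactor of infinite depth with index in $(4,5]$ has the TLJ standard invariant \cite{JMS14,IMPPS15}. By Theorem \ref{thm.tech}, it thus suffices to satisfy Assumptions \ref{assum} on a graph with $\delta^2=d$. For $d=1+4\cos^2(\pi/n)$, this is achieved by Lemmas \ref{lem.expansion} and \ref{lem.diagonal}.

For $d=5$, let $G$ be the star with one lower vertex and five upper leaves. A connection on $G$ is the same as a $5\times5$ matrix of projections whose rows and columns sum to $1$, and its transfer operators are the entries. Following \cite{Bi08}, we form the $2\times2$ and $3\times3$ circulant matrices of spectral projections of $\pi(sl)$ and $\pi(sm)$, and take their block diagonal sum. Let $W_\pi$ be this matrix with its second and third columns exchanged. Its pattern of nonzero entries is primitive. By the character bound, the $W_{\pi_{p,i}}$ are uniformly mixing for $p$ large.

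The nonzero transfer operators of $W_\pi\ov{W_\pi}$ are the spectral projections of $(\pi\ot\ov\pi)(sl)$ and $(\pi\ot\ov\pi)(sm)$. So $\|[(\pi\ot\ov\pi)(g),T]\|_1=O(\partial(T))$ for $g\in\Phi$, uniformly in $\pi$. For $\pi=\pi_{p,0}\oplus\pi_{p,1}$, the space $K(p)^\circ$ is the complement of the fixed vectors of $\pi\ot\ov\pi$. Applying \eqref{eq.lowrank} to $T^{1/2}$ and using the Powers-St{\o}rmer inequality, we see that $K(p)$ is $(\kappa,p/8)$-expanding with $\kappa$ independent of $p$. So \eqref{eq.goal} holds, and Assumptions \ref{assum} follow as in the proof of Lemma \ref{lem.expansion}.
\end{proof}

\begin{thebibliography}{IMPPS15}\small\setlength{\itemsep}{0pt}
\bibitem[Aa87]{Aa87} J. Aaronson, The intrinsic normalising constants of transformations preserving infinite measures. \emph{J. Analyse Math.} {\bf 49} (1987).
\bibitem[AH99]{AH99} M. Asaeda and U. Haagerup, Exotic subfactors of finite depth with Jones indices $(5+\sqrt{13})/2$ and $(5+\sqrt{17})/2$. \emph{Comm. Math. Phys.} {\bf 202} (1999).
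\bibitem[AMP23]{AMP23} N. Afzaly, K. Morrison and D. Penneys, The classification of subfactors with index at most $5\frac14$. \emph{Mem. Amer. Math. Soc.} {\bf 284} (2023). arXiv:1509.00038.
\bibitem[BC25]{BC25} D. Bisch and J. C\'aceres, New hyperfinite subfactors with infinite depth. Preprint, 2025.
\bibitem[Bi94]{Bi94} D. Bisch, An example of an irreducible subfactor of the hyperfinite II$_1$ factor with rational, noninteger index. \emph{J. Reine Angew. Math.} {\bf 455} (1994).
\bibitem[Bi08]{Bi08} J. Bichon, Algebraic quantum permutation groups. \emph{Asian-Eur. J. Math.} {\bf 1} (2008).
\bibitem[BJ97]{BJ97} D. Bisch and V.F.R. Jones, Algebras associated to intermediate subfactors. \emph{Invent. Math.} {\bf 128} (1997).
\bibitem[BNP07]{BNP07} D. Bisch, R. Nicoara and S. Popa, Continuous families of hyperfinite subfactors with the same standard invariant. \emph{Internat. J. Math.} {\bf 18} (2007).
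\bibitem[BV15]{BV15} A. Brothier and S. Vaes, Families of hyperfinite subfactors with the same standard invariant and prescribed fundamental group. \emph{J. Noncommut. Geom.} {\bf 9} (2015). arXiv:1309.5354.
\bibitem[Co76]{Co76} A. Connes, Classification of injective factors. \emph{Ann. of Math.} {\bf 104} (1976).
\bibitem[DGGJ22]{DGGJ22} P. Das, M. Ghosh, S. Ghosh and C. Jones, Unitary connections on Bratteli diagrams. arXiv:2211.03822.
\bibitem[EK98]{EK98} D.E. Evans and Y. Kawahigashi, \emph{Quantum symmetries on operator algebras.} Oxford University Press, 1998.
\bibitem[FRW11]{FRW11} M. Foreman, D.J. Rudolph and B. Weiss, The conjugacy problem in ergodic theory. \emph{Ann. of Math.} {\bf 173} (2011).
\bibitem[Hj01]{Hj01} G. Hjorth, On invariants for measure preserving transformations. \emph{Fund. Math.} {\bf 169} (2001).
\bibitem[IMPPS15]{IMPPS15} M. Izumi, K. Morrison, D. Penneys, E. Peters and N. Snyder, Subfactors of index exactly $5$. \emph{Bull. Lond. Math. Soc.} {\bf 47} (2015). arXiv:1406.2389.
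\bibitem[Io16]{Io16} A. Ioana, Orbit equivalence and Borel reducibility rigidity for profinite actions with spectral gap. \emph{J. Eur. Math. Soc.} {\bf 18} (2016).
\bibitem[IS19]{IS19} A. Ioana and P. Spaas, A class of II$_1$ factors with a unique McDuff decomposition. \emph{Math. Ann.} {\bf 375} (2019).
\bibitem[JMS14]{JMS14} V.F.R. Jones, K. Morrison and N. Snyder, The classification of subfactors of index at most $5$. \emph{Bull. Amer. Math. Soc.} {\bf 51} (2014). arXiv:1304.6141.
\bibitem[JS97]{JS97} V.F.R. Jones and V.S. Sunder, \emph{Introduction to subfactors.} Cambridge University Press, 1997.
\bibitem[Ki26]{Ki26} K. Kitamura, Classifiable C$^*$-algebras have quantum symmetries. arXiv:2609.16999.
\bibitem[KL94]{KL94} L.H. Kauffman and S.L. Lins, \emph{Temperley-Lieb recoupling theory and invariants of $3$-manifolds.} Princeton University Press, 1994.
\bibitem[Li15]{Li15} Z. Liu, Composed inclusions of $A_3$ and $A_4$ subfactors. \emph{Adv. Math.} {\bf 279} (2015).
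\bibitem[Lu94]{Lu94} A. Lubotzky, \emph{Discrete groups, expanding graphs and invariant measures.} Birkh\"auser, 1994.
\bibitem[OP10]{OP10} N. Ozawa and S. Popa, On a class of II$_1$ factors with at most one Cartan subalgebra. \emph{Ann. of Math.} {\bf 172} (2010).
\bibitem[Po94]{Po94} S. Popa, Classification of amenable subfactors of type II. \emph{Acta Math.} {\bf 172} (1994).
\bibitem[PP86]{PP86} M. Pimsner and S. Popa, Entropy and index for subfactors. \emph{Ann. Sci. \'Ecole Norm. Sup.} {\bf 19} (1986).
\bibitem[PV10]{PV10} S. Popa and S. Vaes, Actions of $\F_\infty$ whose II$_1$ factors and orbit equivalence relations have prescribed fundamental group. \emph{J. Amer. Math. Soc.} {\bf 23} (2010).
\bibitem[Sc90]{Sc90} J.K. Schou, \emph{Commuting squares and index for subfactors.} Ph.D. thesis, 1990. arXiv:1304.5907.
\bibitem[Se65]{Se65} A. Selberg, On the estimation of Fourier coefficients of modular forms. \emph{Proc. Sympos. Pure Math.} {\bf 8} (1965).
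\bibitem[We88]{We88} H. Wenzl, Hecke algebras of type $A_n$ and subfactors. \emph{Invent. Math.} {\bf 92} (1988).
\end{thebibliography}

\end{document}
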